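\documentclass[11pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{ass}[lem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{\textbf{The optimal Sobolev range in the nonlinear Lax--Mizohata theorem, and a counterexample for smooth data}}
\author{Claude}
\date{Autonomous unpublished manuscript}

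\begin{document}
\maketitle

\begin{abstract}
For fully nonlinear first-order systems whose principal symbol has a non-real eigenvalue, G.~M\'etivier (2005) and K.~Ndoumajoud and B.~Texier (2020) showed that some $H^\s$ data give rise to no local $H^s$ solution, if $s>1+d/2$ and $\s<2s-1-d/2.$ We extend this to $\s\le 2s-1,$ with no further hypothesis, and prove that the new range is optimal: for every $\s>2s-1$ there is a nowhere hyperbolic quadratic system which has a local $H^s$ solution for every $H^\s$ datum. Among systems of a given large size $N,$ the critical index exceeds $2s-1$ by an amount comparable to $1/N.$ Finally, in dimension $d\ge2,$ we exhibit a nowhere hyperbolic polynomial system which has a local $C^\infty$ solution for every $C^\infty$ datum.
\end{abstract}

\section{Introduction}

This article is about the local solvability of the initial-value problem
\be\label{ivp}
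\left\{\begin{aligned}
&\p_t u+F(t,x,u,\p_x u)=0,\\
&u_{|t=0}=u_{in}\in H^\s(\R^d),
\end{aligned}\right.
\ee
in which $t\ge0,$ $d\ge1,$ and $u$ takes values in $\R^N.$ The nonlinearity $F=F(t,x,u,v)$ is $C^\infty$ near a point $(0,x^0,u^0,v^0),$ and we write
\be\label{symbol}
A(t,x,u,v,\xi):=\sum_{1\le j\le d}\xi_j\,\p_{v_j}F(t,x,u,v)
\ee
for the principal symbol.

Suppose that $A$ has a non-real eigenvalue at this point, and let $s>1+d/2.$ We determine the indices $\s$ for which this alone forces \eqref{ivp} to have no local $H^s$ solution for some datum. Theorem \ref{th:1} shows that every $\s\le 2s-1$ has this property, and Theorem \ref{th:2} shows that no $\s>2s-1$ has it. Theorem \ref{th:3} deals with infinite regularity: for nonlinear systems, the existence of smooth solutions for all smooth data does not imply hyperbolicity.

The necessity of hyperbolicity for linear equations goes back to P.~Lax \cite{Lax} and S.~Mizohata \cite{Mi}. For \eqref{ivp}, G.~M\'etivier \cite{Me} proved non-existence in the range $\s<2s-1-d/2,$ a limit which comes from the microlocal ellipticity theorems of J.-M.~Bony \cite{Bo} and M.~Sabl\'e-Tougeron \cite{ST}. K.~Ndoumajoud and B.~Texier gave a new proof, with the same range (Theorem 1 in \cite{NT1}). To our knowledge this was the best result for general systems. The upper bound on $\s$ is known to be unnecessary when $s>2+d/2$ and the real eigenvalues of $A$ are semi-simple with constant multiplicity \cite{Me,NT2}, and also for complex scalar equations \cite{Me,LMX}. Theorems \ref{th:2} and \ref{th:3} show that some structural hypothesis of this kind is needed. Other nonlinear Lax--Mizohata theorems, such as those of \cite{Wa,LNT} and of Section 3 of \cite{Me}, rule out stable dependence on the data, and are compatible with our examples.

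\section{Assumptions and results}

By a \emph{local $H^s$ solution near $x^0$} we mean a solution of \eqref{ivp} in $C^0([0,T],H^s(B)),$ for some $T>0$ and some ball $B$ centered at $x^0.$

\subsection{Non-existence up to the index $2s-1$}

Our only hypothesis is the ellipticity condition of \cite{Me,NT1}:

\begin{ass}\label{ass}
There is a unit vector $\xi^0\in\R^d$ such that $A(0,x^0,u^0,v^0,\xi^0)$ has a non-real eigenvalue.
\end{ass}

Given $s>1+d/2,$ we put $\theta_0:=\min(1,s-1-d/2)$ and $\kappa_0:=\theta_0/(1+\theta_0).$

\begin{theo}\label{th:1}
Let Assumption {\rm\ref{ass}} hold, let $s>1+d/2,$ and let
\be\label{range}
s\le\s<2s-1+\frac{2\kappa_0(s-1)}{N-\kappa_0}.
\ee
There is $u_{in}\in H^\s(\R^d),$ with $u_{in}(x^0)=u^0$ and $\p_xu_{in}(x^0)=v^0,$ for which \eqref{ivp} has no local $H^s$ solution near $x^0.$ In particular, this holds for all $\s\in[s,2s-1].$
\end{theo}

Section \ref{sec:1} contains the proof.

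\subsection{Optimality of the range}

We call a system \emph{nowhere hyperbolic} if Assumption \ref{ass} holds at every $(x^0,u^0,v^0).$

\begin{theo}\label{th:2}
Let $d\ge1,$ $s>1+d/2$ and $\s>2s-1,$ and let $m$ be an integer with
\be\label{cond:m}
m>\frac{2(\s-1)^2}{\s-2s+1}.
\ee
There is a nowhere hyperbolic system of size $N=4(m+1),$ in which $F$ is a polynomial of degree two in $\p_{x_1}u$ alone, such that for every $u_{in}\in H^\s(\R^d)$ and every $x^0,$ problem \eqref{ivp} has a local $H^s$ solution near $x^0.$
\end{theo}

The system is a first-order form of the pair of complex equations
\be\label{model:2}
\begin{aligned}
(\p_t+i\p_1)(\p_t+\p_1)^m\psi_1&=\big(\p_1(\p_t+\p_1)^m\psi_2\big)^2,\\
(\p_t+i\p_1)(\p_t-\p_1)^m\psi_2&=\big(\p_1(\p_t-\p_1)^m\psi_1\big)^2,
\end{aligned}
\ee
where $\p_j=\p_{x_j}.$ Theorem \ref{th:2} is proved in Section \ref{sec:2}.

The two theorems also agree in their dependence on $N.$ Fix $d$ and $s,$ and let $\s^\star(N)$ be the supremum of the $\s$ for which the conclusion of Theorem \ref{th:1} holds for all systems of size $N$ that satisfy Assumption \ref{ass}. If $m:=\lfloor N/4\rfloor-1\ge8s^2,$ then
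$$\frac{2\kappa_0(s-1)}{N}\le\s^\star(N)-(2s-1)\le\frac{8s^2}{m}.$$
For the upper bound, note that $\s=2s-1+8s^2/m$ satisfies \eqref{cond:m}, and append at most three equations $\p_tu_i=0$ to the system.

\subsection{Smooth solvability without hyperbolicity}

In Theorem \ref{th:2} the system depends on $s.$ From dimension two on, a single system has solutions of infinite regularity.

\begin{theo}\label{th:3}
Let $d\ge2.$ There is a nowhere hyperbolic semilinear system, with polynomial $F,$ such that for every $u_{in}\in C^\infty(\R^d)$ and every $x^0,$ the initial-value problem has a solution in $C^\infty([0,T]\times B),$ for some $T>0$ and some ball $B$ centered at $x^0.$
\end{theo}

Here the system is a first-order form of the complex scalar equation
\be\label{model:3}
P\psi=\psi^2,\qquad P:=\p_t^6+\p_2^6+\p_t\p_1^2\p_2^2+(1+t)\p_1^4.
\ee
Theorem \ref{th:3} is proved in Section \ref{sec:3}.

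\subsection{Remarks}

The proof of Theorem \ref{th:1} borrows from \cite{NT1} the use of a lacunary datum, and a backward estimate for the unstable modes of frequency $\la$ over times close to $1/\la.$ The larger range has two sources. We bound the quadratic remainder in $L^1$ and work near a point where it is no larger than its average; this gains $d/2$ derivatives. We also show that a solution is better than $H^s$ in an initial layer (Proposition \ref{prop:layer}); this takes us past $2s-1.$ The linearization is that of Bony \cite{Bo}, in the form given by Y.~Meyer \cite{Mey}.

In Theorems \ref{th:2} and \ref{th:3}, the unstable modes are cancelled by quadratic interactions of much faster waves, which vanish near $t=0.$ This is the principle of convex integration, due to J.~Nash \cite{Nash} and developed for fluids by C.~De~Lellis and L.~Sz\'ekelyhidi \cite{DS}. In \eqref{model:2}, each of two characteristic families corrects the errors of the other. A similar crossed structure was used by R.~M.~Chen, A.~Vasseur and C.~Yu \cite{CVY} for continuous solutions of strictly hyperbolic conservation laws. Here the high multiplicity of the real characteristics gives high regularity.

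For \eqref{model:3}, the waves are Gaussian approximate solutions of the type used by L.~H\"ormander \cite{Ho1}. Waves which grow and then decay are classical in counterexamples to uniqueness \cite{Pl}, and the concentration of the error on short time intervals recalls P.~Isett's gluing \cite{Is}. That analytic nonlinear Cauchy problems may have several smooth solutions was discovered by M\'etivier \cite{Me2}; see also \cite{Ho2}. The new point in Theorem \ref{th:3} is existence for all data.

We do not determine the exact value of $\s^\star(N),$ nor whether Theorem \ref{th:3} holds for $d=1.$

Throughout, $\phi\in C_c^\infty(\R;[0,1])$ is even, equal to $1$ on $[-1,1]$ and supported in $[-2,2].$ We let $S_j=\phi(2^{-j}|D|)$ and $\Delta_j=S_j-S_{j-1}$ for $j\ge0,$ with $S_{-1}=0.$ The dyadic estimates and the growth bound that we need are proved in Appendices \ref{app:A} and \ref{app:B}.

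\section{Non-existence: proof of Theorem \ref{th:1}}\label{sec:1}

We take $x^0=0$ and set $r:=s-1.$ Assumption \ref{ass} forces $N\ge2.$ In this section, Fourier multipliers act in $x$ only, and $X\lessapprox Y$ means $X\le C(\log\mu)^CY,$ where $\mu$ (later $\la$) is the large frequency under study.

\subsection{The initial datum}

The upper bound in \eqref{range} equals $1+2rN/(N-\kappa_0).$ Since $r>1/2\ge\kappa_0,$ we can choose $\theta\in(0,\theta_0),$ then $b_1$ and $\s_1,$ so that, with $\kappa:=\theta/(1+\theta),$
\be\label{param}
r<b_1<\frac{rN}{N-\kappa},\qquad \max(\s,1+b_1+\kappa)<\s_1<1+2b_1.
\ee
The real matrix $A(0,0,u^0,v^0,\xi^0)$ has an eigenvalue in the open upper half-plane. Let $\Gamma$ be a small circle around it in that half-plane, and $\Pi$ the associated spectral projector. Choose $\vec e\in\R^N$ with $\Pi\vec e\ne0,$ and let
\be\label{datum}
u_{in}(x):=\phi(|x|)\Big(u^0+x\cdot v^0+\sum_{n\ge1}4^{-n\s_1}\big(\cos(4^nx\cdot\xi^0)-1\big)\vec e\,\Big).
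\ee
Then $u_{in}(0)=u^0,$ $\p_xu_{in}(0)=v^0,$ and
\be\label{datum:reg}
\|\Delta_j(\chi u_{in})\|_{L^2}\lesssim2^{-j\s_1}\qquad\mbox{for each }\chi\in C_c^\infty(\R^d).
\ee
In particular $u_{in}\in H^\s.$

Suppose that $u\in C^0([0,T],H^s(B))$ solves \eqref{ivp}. After shrinking $T$ and $B,$ we may assume that $T\le1,$ that $B$ lies in the unit ball, and that $F$ is smooth and compactly supported on the whole space. By Sobolev embedding, $u(t)$ is bounded in $C^{1,\theta}(B),$ hence $\p_tu(t)$ is bounded in $C^{0,\theta}(B).$ For $\chi\in C_c^\infty(B)$ this gives
$$\|(1-S_j)\p_x(\chi u)\|_{L^\infty}\lesssim2^{-j\theta},\qquad\|\p_tS_j\p_x(\chi u)\|_{L^\infty}\lesssim2^{j(1-\theta)}.$$
Taking $2^{-j}$ comparable to the time increment, we see that $\chi u$ and $\p_x(\chi u)$ are $\theta$-H\"older jointly in $(t,x).$

\subsection{Improved regularity in the initial layer}

\begin{prop}\label{prop:layer}
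For $b=b_1$ and every $\chi\in C_c^\infty(B),$ we have
\be\label{Hb}
2^j\|\Delta_j(\chi u)(t)\|_{L^2}\lesssim(t+2^{-j})^{b},\qquad j\ge0,\quad 0\le t\le T.
\ee
\end{prop}

\begin{proof}
The left-hand side is $O(2^{-jr}),$ so \eqref{Hb} holds for $b=r.$ By \eqref{param}, we have $N(1-r/b_1)=\kappa-2\e$ for some $\e>0.$ We assume \eqref{Hb} for some $b\in[r,b_1]$ and all $\chi,$ and prove it for the exponent $\min(b+\e,b_1).$ The result follows in finitely many steps.

Fix $t$ and $j,$ and set $\mu=2^j,$ $\tau=t+\mu^{-1}.$ We may assume that $j$ is large. We may also assume $\tau\le\mu^{-r/b_1},$ since otherwise $\mu^{-r}\le\tau^{b_1}.$ Thus
\be\label{taumu}
1\le(\tau\mu)^N\le\mu^{\kappa-2\e}.
\ee
Let $L=j^2,$ $\tau'=L^N\tau$ and $\rho=\mu^{-1+\kappa}.$ Then $\tau'\le\rho\le T,$ because $N\ge2.$

\medskip
{\it 1. Paralinearization.} Let $\chi^\sharp\in C_c^\infty(B)$ be equal to $1$ near the support of $\chi,$ and put
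$$V=(\chi^\sharp u,\p_x(\chi^\sharp u)),\qquad \mathbf A(t,x)=\p_vF(t,x,V),\qquad z=\Delta_j(\chi u).$$
On $[0,\tau']$ we have $\|\Delta_kV\|_{L^2}\lesssim\min\big((\tau'+2^{-k})^b,2^{-kr}\big).$ For an integer $M\ge b+1,$ it follows that
$$\sum_{k\le j}2^{(k-j)M}\|\Delta_kV\|_{L^2}+\sum_{k>j}\|\Delta_kV\|_{L^2}\lesssim j(\tau')^b\lessapprox\tau^b.$$
We apply Lemma \ref{lem:para} to $\p_t(\chi u)=-\chi F(t,x,V),$ and to $\p_x(\chi u)=\chi\p_x(\chi^\sharp u)+(\p_x\chi)\chi^\sharp u,$ which is also a smooth function of $x$ and of the bounded map $V.$ Since $\|\Delta_j(\chi^\sharp u)\|_{L^2}\lessapprox\mu^{-1}\tau^b,$ both
$$\p_tz+\chi\mathbf A\cdot\Delta_j\p_x(\chi^\sharp u)\qquad\mbox{and}\qquad\p_xz-\chi\Delta_j\p_x(\chi^\sharp u)$$
have $L^2$ norm $\lessapprox\mu^{-\theta}\tau^b.$ Hence, on $[0,\tau'],$
\be\label{eq:z}
\|\p_tz+\mathbf A\cdot\p_xz\|_{L^2}\lessapprox\mu^{-\theta}\tau^b,\qquad\mu\|z\|_{L^2}\lessapprox\tau^b.
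\ee

{\it 2. Freezing the coefficients.} Let $g$ be a Schwartz function with $\|g\|_{L^2}=1$ and $\hat g$ supported in the unit ball. Let $g_y(x)=\rho^{-d/2}g((x-y)/\rho),$ so that $\int\|g_yz\|_{L^2}^2\,dy=\|z\|_{L^2}^2.$ The spectrum of $g_yz$ lies in $\{|\xi|\le3\mu\},$ and
$$\begin{aligned}(\p_t+\mathbf A(0,y)\cdot\p_x)(g_yz)={}&g_y(\p_tz+\mathbf A\cdot\p_xz)+g_y\big(\mathbf A(0,y)-\mathbf A\big)\cdot\p_xz\\&+(\mathbf A(0,y)\cdot\p_xg_y)z.\end{aligned}$$
On $[0,\tau']$ we have $|\mathbf A(0,y)-\mathbf A|\lesssim\rho^\theta(1+|x-y|/\rho).$ By \eqref{eq:z}, the $L^2_{x,y}$ norm of the right-hand side is
$$\lessapprox\big(\mu^{-\theta}+\rho^\theta+(\mu\rho)^{-1}\big)\tau^b\lesssim\mu^{-\kappa}\tau^b.$$
We apply Lemma \ref{lem:growth} to $g_yz$ and take the $L^2$ norm in $y.$ The term containing $e^{-L}$ is $O(\mu^{-\infty}).$ With \eqref{datum:reg} and \eqref{taumu}, we obtain
$$\mu\|z(t)\|_{L^2}\lessapprox(\tau\mu)^{N-1}\big(\mu^{1-\s_1}+(\tau\mu)\mu^{-\kappa}\tau^b\big)\le\mu^{-2\e}\big(\mu^{1+\kappa-\s_1}+\tau^b\big).$$
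One factor $\mu^{-\e}$ absorbs the logarithms. Since $\s_1-1-\kappa>b_1$ and $\mu^{-1}\le\tau,$ we conclude that $\mu\|z(t)\|_{L^2}\lesssim\tau^{b_1}+\tau^{b+\e}.$
\end{proof}

\subsection{Linearization near a good point}

Write $A_y=\p_vF(0,y,u_{in}(y),\p_xu_{in}(y)).$ We fix a small ball $B_0$ centered at $0,$ with $\overline{2B_0}\subset B,$ such that for $y\in B_0$ the resolvent of $\xi^0\cdot A_y$ is uniformly bounded on $\Gamma,$ and the spectral projector $\Pi_y$ defined by $\Gamma$ satisfies
\be\label{pola}
|\Pi_y\vec e\,|\ge|\Pi\vec e\,|/2.
\ee
Let $\chi\in C_c^\infty(B)$ be equal to $1$ on $2B_0.$ By \eqref{param}, we can fix $\eta\in(0,1)$ so small that
\be\label{eta}
\theta(1-\eta)\ge\eta,\qquad(1-\eta)(1+2b_1)-\eta d/2\ge\s_1+\eta.
\ee
For large $n,$ we now set $\la=4^n,$ $J=\lfloor2n(1-\eta)\rfloor$ and $\rho=2^{-J}\simeq\la^{-1+\eta}.$ Let
$$\bar u=S_J(\chi u),\qquad w=\chi u-\bar u,\qquad\bar U=(\bar u,\p_x\bar u),\qquad W=(w,\p_xw).$$
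For $t\le\rho,$ Proposition \ref{prop:layer} gives $\|W(t)\|_{L^2}\lesssim\sum_{j>J}\min(\rho^{b_1},2^{-jr})\lessapprox\rho^{b_1}.$ By averaging over $B_0,$ we find a point $y\in B_0,$ depending on $n,$ such that
\be\label{good}
\int_0^\rho\!\!\int_{B(y,\rho)}|W|^2\,dx\,dt\lessapprox\rho^{1+d+2b_1}.
\ee
On $[0,\rho]\times B(y,\rho),$ Taylor's formula gives
\be\label{eq:w}
\p_tw+\bar A\cdot\p_xw+\bar Bw=h+q,\qquad|q|\lesssim|W|^2,
\ee
with $\bar A=\p_vF(t,x,\bar U),$ $\bar B=\p_uF(t,x,\bar U)$ and $h=-\p_t\bar u-F(t,x,\bar U).$ On the same set,
\be\label{coef}
|\p_x^\alpha(\bar A,\bar B,h)|\lesssim\rho^{-|\alpha|}\quad\mbox{for all $\alpha,$}\qquad|\bar A-A_y|\lesssim\rho^\theta.
\ee

\subsection{Localization at the frequency of the datum}

Fix an integer $K$ with $(K-1)\eta\ge\s_1,$ and non-zero cut-offs $\gamma_0,\dots,\gamma_K\in C_c^\infty(B(0,1);[0,1])$ with $\gamma_{k+1}=1$ near the support of $\gamma_k.$ With $L=n^2,$ we let
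$$g_k(x)=\gamma_k\Big(\frac{x-y}\rho\Big),\qquad\Omega_k=\Big\{|\xi-\la\xi^0|\le\frac{(k+1)\la}{2(K+1)}\Big\},\qquad\tau_k=\frac{L^{Nk+1}}\la.$$
Then $\tau_K\le\rho$ for large $n.$ Let $P_k$ be the Fourier multiplier by the indicator function of $\Omega_k.$ By \eqref{eq:w}, for $k<K,$
\be\label{eq:gw}
(\p_t+A_y\cdot\p_x)(g_kw)=f_k,
\ee
where
$$f_k=g_k(A_y-\bar A)\cdot\p_x(g_{k+1}w)+(A_y\cdot\p_xg_k-g_k\bar B)\,g_{k+1}w+g_kh+g_kq.$$

Call a function $c(x)$ \emph{slow} if it is supported in $B(y,\rho)$ and $|\p^\alpha c|\lesssim\rho^{-1-|\alpha|}$ for all $\alpha.$ In a region $|\xi|\gtrsim\la$ we have $\rho|\xi|\gtrsim|\xi|^\eta,$ so that $\hat c(\xi)=O(|\xi|^{-\infty})$ there, uniformly in $n.$ Consequently
\be\label{slow}
\|P_kc\|_{L^2}+\|P_k\,c\,(1-P_{k+1})\|_{L^2\to L^2}=O(\la^{-\infty}).
\ee
The functions $g_k$ and $g_k\bar u(0)$ are slow, and every frequency in \eqref{datum} other than $\la\xi^0$ is at distance at least $\la/4$ from $\Omega_K.$ Therefore
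\be\label{w0}
\widehat{g_kw}(0,\xi)=\tfrac12\la^{-\s_1}\hat g_k(\xi-\la\xi^0)\,\vec e+O(\la^{-\infty}),\qquad\xi\in\Omega_K.
\ee

\begin{lem}\label{lem:f0}
We have $\displaystyle\rho^{-d/2}\int_0^{\tau_0}\|P_0f_0\|_{L^2}\,dt\lessapprox\la^{-\s_1-\eta}.$
\end{lem}

\begin{proof}
Let $m_k=\rho^{-d/2}\sup_{[0,\tau_k]}\|P_k(g_kw)\|_{L^2}.$ The coefficients of the first two terms in $f_k$ are slow, and so is $g_kh.$ For the last term we use Bernstein's inequality $\|P_k(g_kq)\|_{L^2}\lesssim\la^{d/2}\|g_kq\|_{L^1}$ and \eqref{good}. With \eqref{coef}, \eqref{slow}, and then \eqref{eta}, we find
\be\label{fk}
\begin{aligned}
\rho^{-d/2}\int_0^{\tau_{k+1}}\|P_kf_k\|_{L^2}\,dt&\lessapprox\big(\rho^\theta+(\la\rho)^{-1}\big)m_{k+1}+(\la\rho)^{d/2}\rho^{1+2b_1}\\&\lesssim\la^{-\eta}(m_{k+1}+\la^{-\s_1}).
\end{aligned}
\ee
By \eqref{w0}, $\rho^{-d/2}\|P_k(g_kw)(0)\|_{L^2}\lesssim\la^{-\s_1}.$ Lemma \ref{lem:growth}, applied to $P_k(g_kw),$ then gives
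$$m_k\lessapprox\la^{-\s_1}+\la^{-\eta}m_{k+1},\qquad k<K.$$
Since $w$ is bounded, $m_K\lesssim1.$ By the choice of $K,$ it follows that $m_1\lessapprox\la^{-\s_1}.$ We conclude by \eqref{fk} with $k=0.$
\end{proof}

\subsection{Conclusion}

Let $Z(t)=\rho^{-d}\,\widehat{g_0w}(t,\la\xi^0).$ It is bounded, and by \eqref{eq:gw},
$$Z'+i\la(\xi^0\cdot A_y)Z=\Phi,\qquad\Phi(t):=\rho^{-d}\int f_0(t,x)\,g_1(x)e^{-i\la x\cdot\xi^0}\,dx.$$
As $g_1$ is slow, $\|(1-P_0)(g_1e^{i\la x\cdot\xi^0})\|_{L^2}=O(\la^{-\infty}).$ Thus $|\Phi|\lesssim\rho^{-d/2}\|P_0f_0\|_{L^2}+O(\la^{-\infty}).$ The matrix
$$G(t)=\frac1{2i\pi}\int_\Gamma e^{i\la t\zeta}(\zeta-\xi^0\cdot A_y)^{-1}\,d\zeta$$
satisfies $G(0)=\Pi_y,$ $(GZ)'=G\Phi,$ and $|G(t)|\lesssim e^{-c\la t}$ for some $c>0.$ We integrate over $[0,\tau_0]$ and use Lemma \ref{lem:f0}:
$$|\Pi_yZ(0)|\lesssim e^{-cn^2}+\int_0^{\tau_0}|\Phi|\,dt\lessapprox\la^{-\s_1-\eta}.$$
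But \eqref{w0} and \eqref{pola} give $|\Pi_yZ(0)|\gtrsim\la^{-\s_1},$ since $\rho^{-d}\hat g_0(0)=\int\gamma_0>0.$ For large $n$ this is a contradiction, and Theorem \ref{th:1} is proved.

\section{Optimality: proof of Theorem \ref{th:2}}\label{sec:2}

We set $r=s-1,$ $a=\s-1$ and $b=1+a/m.$ Then $d<2r<a,$ and \eqref{cond:m} reads $m(a-2r)>2a^2.$ It follows that
\be\label{ineq}
m>2a,\qquad b<\frac32,\qquad br<\frac a2,\qquad a(b-1)<\frac{a-d}2.
\ee

We work on $\R\times\T^d,$ with $\T=\R/2\pi\mathbb Z.$ In this section $S_j$ and $\Delta_j$ act in $(t,x),$ and $\|f\|:=\sup_t\|f(t)\|_{L^2(\T^d)}.$ Let $\cB$ be the Banach space of bounded continuous maps $f:\R\to L^2(\T^d)$ such that
\be\label{def:B}
\|f\|_\cB:=\sup_{j\ge0}2^{ja}\|\Delta_jf\|<\infty.
\ee
For $\la\ge1,$ we write
\be\label{def:O}
f=O_\la(\e)\qquad\mbox{if}\qquad\|\p_{t,x}^\alpha f\|\le C_\alpha\,\e\la^{|\alpha|}\quad\mbox{for all }\alpha.
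\ee
The rules for these notions are collected in Lemma \ref{lem:B}. In particular, $\cB$ is an algebra.

\subsection{The system}

Let $X_1=\p_t+\p_1,$ $X_2=\p_t-\p_1$ and $Z=\p_t+i\p_1.$ For $k\in\{1,2\},$ put $k'=3-k$ and expand $X_k^m=\sum_{l=0}^m\beta_{k,l}\p_t^l\p_1^{m-l}.$ The unknowns are complex functions $u_{k,l},$ $0\le l\le m,$ which stand for $\p_t^l\p_1^{m-l}\psi_k$ in \eqref{model:2}. With $\beta_k\cdot u_i:=\sum_l\beta_{k,l}u_{i,l},$ the system is
\be\label{sys:2}
\p_tu_{k,l}=\p_1u_{k,l+1}\quad(l<m),\qquad Z(\beta_k\cdot u_k)=\big(\p_1(\beta_k\cdot u_{k'})\big)^2.
\ee
Since $\beta_{k,m}=1,$ it can be solved for $\p_tu.$ Taking real and imaginary parts, we get a system $\p_tu+F(\p_1u)=0$ of size $4(m+1),$ with $F$ of degree two.

At a state where $\p_1(\beta_k\cdot u_{k'})=c_k,$ the linearized system is satisfied by $(\p_t^l\p_1^{m-l}\psi_k)$ as soon as $\cL\psi=0,$ where
\be\label{def:L}
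\cL_k\psi:=ZX_k^m\psi_k-2c_k\p_1X_k^m\psi_{k'}.
\ee
There is a non-zero solution proportional to $e^{i(x_1-\zeta t)}$ whenever $(\zeta-i)^2=4c_1c_2.$ The two roots $\zeta$ are thus eigenvalues of the principal symbol at $\xi=(1,0,\dots,0).$ Their sum is $2i,$ so the system is nowhere hyperbolic.

\subsection{Reduction to vanishing Cauchy data}

We take $x^0=0.$ The system is invariant under the addition of constants and under $u\mapsto\e^{-1}u(\e t,\e x).$ It therefore suffices to solve it near the origin, for one $\e>0,$ with the datum $x\cdot\p_xu_{in}(0)+v^\e,$ where
$$v^\e(x):=\phi(|x|)\,\e^{-1}\big(u_{in}(\e x)-u_{in}(0)-\e x\cdot\p_xu_{in}(0)\big).$$
We regard $v^\e$ as a function on $\T^d.$ It tends to $0$ in $H^\s$ as $\e\to0.$ Indeed, on $B(0,3)$ the factor multiplying $\phi$ tends to $0$ uniformly, and its Sobolev seminorm of order $\s,$ which ignores affine functions, is $O(\e^{\s-1-d/2}).$

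Let $u^{\rm aff}$ be the solution of \eqref{sys:2} which is affine in $(t,x)$ and has datum $x\cdot\p_xu_{in}(0).$ From now on $c_k:=\p_1(\beta_k\cdot u^{\rm aff}_{k'}).$ These constants do not depend on $\e.$ We extend $v^\e$ by
$$\hat u^{\rm ext}_{k,l}(t,\xi):=\sum_{n=0}^m(-i)^l\varphi_n^{(l)}(t\xi_1)\,\hat v^\e_{k,n}(\xi),\qquad\varphi_n(\tau):=\phi(\tau)\frac{(i\tau)^n}{n!}.$$
Then $u^{\rm ext}\in C^0(\R,H^\s)$ has datum $v^\e$ and satisfies the linear equations in \eqref{sys:2}. Its $j$th spatial dyadic block is $O_{2^j}(2^{-j\s}\|v^\e\|_{H^\s}).$ By Lemma \ref{lem:B}, the functions
$$g_k:=-Z(\beta_k\cdot u_k^{\rm ext}),\qquad h_k:=\p_1(\beta_k\cdot u_{k'}^{\rm ext})$$
tend to $0$ in $\cB$ as $\e\to0.$

We look for a solution $u_{k,l}=u^{\rm aff}_{k,l}+u^{\rm ext}_{k,l}+\p_t^l\p_1^{m-l}\psi_k.$ It is enough to find $\psi\in C^{m+1},$ whose derivatives of order $m$ belong to $C^0(\R,H^s)$ and vanish at $t=0,$ such that
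\be\label{reduced}
ZX_k^m\psi_k=g_k+2c_kz_k+z_k^2,\qquad z_k:=h_k+\p_1X_k^m\psi_{k'},\qquad k=1,2.
\ee

Let $\Lambda$ be a large integer. The frequencies and amplitudes of the waves will be
\be\label{scales}
\la_j=\Lambda\,2^{\lceil bj\rceil},\qquad\delta_j=\delta\,2^{-ja/2},\qquad\delta=\Lambda^{-m/2}.
\ee
Note that $\la_{j+1}\ge2\la_j$ and $\la_j\ge2^j.$ We construct $\psi$ from two auxiliary unknowns $f=(f_1,f_2)$ and $p=(p_1,p_2)$ in the ball
\be\label{ball}
\|f_k\|_\cB\le\delta^2,\qquad\|p_k\|_\cB\le\delta^2,\qquad k=1,2.
\ee
Below, the constants may depend on $d,$ $s,$ $\s,$ $m,$ $c_1,$ $c_2,$ but not on $\Lambda,$ $\e,$ $j,$ $f,$ $p.$

\subsection{The initial layer}

Let $\tilde\psi^j$ solve $\cL\tilde\psi^j=\Delta_jf$ with zero Cauchy data. For each spatial frequency $|\xi|\le2^{j+1},$ this is a system of ordinary differential equations of order $m+1,$ in normal form. In the variable $2^jt,$ its coefficients are bounded and its source is $2^{-j(m+1)}\widehat{\Delta_jf}.$ Duhamel's formula and Parseval's identity then give
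\be\label{psij}
\psi^j:=\phi(2^jt)\tilde\psi^j=O_{2^j}\big(2^{-j(m+1)}\delta_j^2\big),\qquad R^j:=\Delta_jf-\cL\psi^j=O_{2^j}(\delta_j^2).
\ee
The error $R^j$ vanishes for $|t|\le2^{-j}.$ We set
\be\label{def:y}
\psi^{\rm reg}:=\sum_{j\ge0}\psi^j,\qquad y_k:=p_k+\p_1X_k^m\psi^{\rm reg}_{k'}.
\ee
By Lemma \ref{lem:B}, $\|y_k\|_\cB\lesssim\delta^2.$ By \eqref{def:L},
\be\label{eq:reg}
ZX_k^m\psi_k^{\rm reg}=f_k-\sum_jR_k^j+2c_k(y_k-p_k).
\ee

\subsection{Oscillations}

We use the phases $\vartheta_1=x_1+t$ and $\vartheta_2=x_1-t.$ We have $X_{k'}\vartheta_k=0,$ whereas $X_k\vartheta_k,$ $Z\vartheta_k$ and $\p_1\vartheta_k$ are non-zero constants. A \emph{$k$-wave of index $j$} is a sum $\sum_\omega\mathsf a_\omega(t,x)e^{i\omega\vartheta_k}$ over integers $\la_j/2\le|\omega|\le2\la_j,$ whose amplitudes vanish near $t=0$ and satisfy
$$\sum_\omega\|\p^\alpha\mathsf a_\omega\|\lesssim\delta_j2^{j|\alpha|}\qquad\mbox{for all }\alpha.$$
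By \eqref{psij},
$$w_k^j:=\delta_j\big(1-\phi(2^{j+1}t)\big)e^{i\la_j\vartheta_k}-\frac{R_k^j}{2\delta_j}\,e^{-i\la_j\vartheta_k}$$
is such a wave. The cut-off $1-\phi(2^{j+1}t)$ equals $1$ on the support of $R^j,$ so the non-oscillating part of $(w_k^j)^2$ is exactly $-R_k^j.$ Define
$$q_k^j:=2\Big(c_k+S_jy_k+\sum_{i<j}w_k^i\Big)w_k^j+(w_k^j)^2+R_k^j,\qquad H_k:=2\sum_j\big((1-S_j)y_k\big)w_k^j,$$
and $w_k=\sum_jw_k^j,$ $q_k=\sum_jq_k^j.$ These series converge uniformly, since $a>d$ gives $\sum_j\delta_j2^{jd/2}\lesssim\delta.$ Expanding the square, we find
\be\label{square}
2c_k(y_k+w_k)+(y_k+w_k)^2=2c_ky_k+y_k^2+H_k+q_k-\sum_jR_k^j.
\ee

\begin{lem}\label{lem:waves}
The function $q_k^j$ is a $k$-wave of index $j,$ and $\|H_k\|_\cB\lesssim\Lambda^{a-m/2}\delta^2.$
\end{lem}

\begin{proof}
The frequencies in $q_k^j$ are $\pm\la_j,$ $\pm2\la_j$ and $\pm\la_j\pm\la_i$ with $i<j.$ They lie in the required range. For $i\le j,$ the derivatives of order $\alpha$ of the amplitudes of $w_k^i$ are $O(\delta_i2^{id/2}2^{j|\alpha|})$ in $L^\infty,$ and those of $c_k+S_jy_k$ are $O(2^{j|\alpha|}).$ The first claim follows from Leibniz's rule.

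For $i>j,$ we have $(\Delta_iy_k)w_k^j=O_{\max(2^i,\la_j)}(\delta^22^{-ia}\delta_j2^{jd/2}).$ We sum over $i,$ using Lemma \ref{lem:B}(i) when $2^i\le\la_j$ and Lemma \ref{lem:B}(ii) when $2^i>\la_j.$ This gives
$$\big\|((1-S_j)y_k)w_k^j\big\|_\cB\lesssim\delta^2\delta_j2^{jd/2}(2^{-j}\la_j)^a\lesssim\delta^3\Lambda^a\,2^{j(a(b-1)-(a-d)/2)},$$
which is summable in $j$ by \eqref{ineq}.
\end{proof}

\subsection{Potentials for the waves}

Let $Q$ be $ZX_k^m$ or $\p_1X_k^m.$ Then
$$Q(\mathsf a\,e^{i\omega\vartheta_k})=\gamma\,\omega^{m+1}e^{i\omega\vartheta_k}(1-K_\omega)\mathsf a,$$
where $\gamma\ne0$ is a constant and $K_\omega$ is a fixed polynomial in $\omega^{-1}\p_{t,x}$ with no constant term. For a $k$-wave $W=\sum\mathsf a_\omega e^{i\omega\vartheta_k}$ of index $j,$ we let
$$Q^\dagger W:=\sum_\omega\gamma^{-1}\omega^{-m-1}e^{i\omega\vartheta_k}\sum_{0\le n<m}K_\omega^n\mathsf a_\omega.$$
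This is linear in the amplitudes and vanishes near $t=0.$ We have $QQ^\dagger W-W=-\sum e^{i\omega\vartheta_k}K_\omega^m\mathsf a_\omega,$ and each application of $K_\omega$ gains a factor $2^j/\la_j.$ Moreover $X_{k'}$ differentiates only the amplitudes. Hence
\be\label{dagger}
\begin{gathered}
Q^\dagger W=O_{\la_j}(\delta_j\la_j^{-m-1}),\\
QQ^\dagger W-W=O_{\la_j}\big(\delta_j(2^j/\la_j)^m\big),\qquad\p_{t,x}X_{k'}^mQ^\dagger W=O_{\la_j}\big(\delta_j(2^j/\la_j)^m\big).
\end{gathered}
\ee
We set
$$\psi_k^{\rm osc}:=\sum_j\Big((ZX_k^m)^\dagger q_k^j+(\p_1X_{k'}^m)^\dagger w_{k'}^j\Big).$$
By \eqref{dagger},
\be\label{eq:osc}
\p_1X_k^m\psi_{k'}^{\rm osc}=w_k+E_k,\qquad ZX_k^m\psi_k^{\rm osc}=q_k+E_k',
\ee
where, by Lemma \ref{lem:B}(i), the identity $m(b-1)=a,$ and $b<3/2,$
\be\label{est:E}
\|E_k\|_\cB+\|E_k'\|_\cB\lesssim\sum_j\delta_j(2^j/\la_j)^m\la_j^a\lesssim\delta\Lambda^{a-m}\sum_j2^{ja(b-3/2)}\lesssim\Lambda^{a-m/2}\delta^2.
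\ee

\subsection{Conclusion}

Let $\psi=\psi^{\rm reg}+\psi^{\rm osc},$ and suppose that
\be\label{fixed}
f_k=g_k+2c_kh_k+\big(2c_kE_k-E_k'+y_k^2+H_k\big),\qquad p_k=h_k+E_k.
\ee
Then $z_k=y_k+w_k,$ by \eqref{def:y} and \eqref{eq:osc}. By \eqref{eq:reg}, \eqref{eq:osc} and \eqref{fixed},
$$ZX_k^m\psi_k=g_k+2c_ky_k+y_k^2+H_k+q_k-\sum_jR_k^j.$$
In view of \eqref{square}, this is \eqref{reduced}.

It remains to solve \eqref{fixed}. It has the form $(f,p)=(g+2ch,h)+\mathcal N(f,p),$ where $\mathcal N$ does not depend on $\e.$ The functions $R^j$ and $y$ are linear in $(f,p),$ and $w^j$ is affine, so $\mathcal N$ is a polynomial map of degree at most two. By Lemma \ref{lem:waves}, \eqref{est:E} and $\|y_k^2\|_\cB\lesssim\delta^4,$ it is $O(\Lambda^{a-m/2}\delta^2)$ on the ball \eqref{ball} of radius $\delta^2.$ Its homogeneous parts obey the same bound, so by polarization its Lipschitz constant on this ball is $O(\Lambda^{a-m/2}).$ Recall that $m>2a.$ We choose $\Lambda$ large, and then $\e$ small. The right-hand side of \eqref{fixed} is then a contraction of the ball into itself, and has a fixed point.

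By \eqref{psij}, \eqref{dagger} and $a>d,$ the series defining $\psi$ converge in $C^{m+1}.$ Each term has zero Cauchy data. The derivatives of order $m$ of the $j$th terms have $H^s$ norm $\lesssim2^{j(s-\s)}+\delta_j\la_j^{r},$ uniformly in time. This is summable, because $br<a/2.$ These derivatives of $\psi$ therefore belong to $C^0(\R,H^s),$ and Theorem \ref{th:2} is proved.

\section{Smooth data: proof of Theorem \ref{th:3}}\label{sec:3}

In this section $\|\cdot\|_k$ is the $C^k$ norm on $\R^{1+d}.$ We let $C_b^\infty$ be the space of complex functions for which all these norms are finite, and $\cD$ the subspace of those which vanish for $t\notin[0,1].$ The operator $P$ is defined in \eqref{model:3}. The theorem will follow from:

\begin{prop}\label{prop:strip}
Given $v\in C_b^\infty,$ there is $\e_0>0$ such that for every $R\in\cD$ with $\|R\|_{49}\le\e_0,$ the equation
$$Pw-2vw-w^2+R=0$$
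has a solution $w\in\cD.$
\end{prop}

\subsection{The system, and reduction to Proposition \ref{prop:strip}}

The unknowns are complex functions $u_\alpha,$ for $\alpha=(\alpha_0,\alpha_1,\alpha_2)\in\N^3$ with $|\alpha|\le5.$ They stand for $\p^\alpha\psi=\p_t^{\alpha_0}\p_1^{\alpha_1}\p_2^{\alpha_2}\psi.$ The system is the real form of
\be\label{sys:3}
\left\{\begin{aligned}
&\p_tu_\alpha=u_{\alpha+(1,0,0)},&&|\alpha|\le4,\\
&\p_tu_\alpha=\p_2u_{\alpha+(1,0,-1)},&&|\alpha|=5,\ \alpha_2>0,\\
&\p_tu_\alpha=\p_1u_{\alpha+(1,-1,0)},&&|\alpha|=5,\ \alpha_2=0<\alpha_1,\\
&\p_tu_{500}+\p_2u_{005}+u_{122}+(1+t)u_{040}=u_{000}^2.
\end{aligned}\right.
\ee
Its principal symbol has constant coefficients. The rows belonging to the six unknowns $u_{(l,0,5-l)}$ involve only these unknowns, and at $\xi=(0,1,0,\dots,0)$ they form a block whose sixth power is $-{\rm Id}.$ So the system is nowhere hyperbolic.

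Let $u_{in}$ be smooth. We may assume that it has compact support. Let $u^\flat$ be the solution of the first three lines of \eqref{sys:3} with datum $u_{in}$ and with $u^\flat_{500}$ constant in time. It is obtained by integration in $t,$ by descending induction on $\alpha_0.$ Then $u_\alpha=u_\alpha^\flat+\p^\alpha\psi$ solves the initial-value problem if $\psi$ has zero Cauchy data and
\be\label{eq:psi3}
P\psi=(h+\psi)^2+g,
\ee
where $h=u^\flat_{000},$ and $-g$ is the left-hand side of the last line of \eqref{sys:3} evaluated at $u^\flat.$ After a truncation at large times, $g$ and $h$ belong to $C_c^\infty.$

Equation \eqref{eq:psi3} has a formal power series solution in $t.$ By Borel's lemma, there is $\psi^0\in C_c^\infty,$ with zero Cauchy data, such that $Q=P\psi^0-(h+\psi^0)^2-g$ vanishes to infinite order at $t=0.$ For small $T,$ the function $R={\bf1}_{t\ge0}\,\phi(t/T)Q$ belongs to $\cD,$ and $\|R\|_{49}\to0$ as $T\to0.$ Proposition \ref{prop:strip}, with $v=h+\psi^0,$ then gives a smooth solution $\psi=\psi^0+w$ of \eqref{eq:psi3} on $[0,T]\times\R^d,$ with zero Cauchy data. This proves Theorem \ref{th:3}, given the proposition.

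\subsection{The iteration}

For $\mu\ge8,$ let $I_\mu=[1/\mu,1-1/\mu]$ and
$$\Sigma_\mu f:={\bf1}_{[0,1]}(t)\,\big(1-\phi(\mu t)\big)\big(1-\phi(\mu(1-t))\big)\,\phi(\mu^{-1}|D_{t,x}|)f.$$
For $f\in\cD,$ the function $\Sigma_\mu f\in\cD$ vanishes for $t\notin I_\mu,$ and
\be\label{smoothing}
\|\Sigma_\mu f\|_k\le C_k\mu^k\|f\|_0,\qquad\|f-\Sigma_\mu f\|_l\le C_k\mu^{l-k}\|f\|_k\quad(l\le k).
\ee
These are the usual bounds for a mollifier. The time cut-off respects the second one because $f$ vanishes to infinite order at $t=0$ and $t=1.$

One step of the iteration is as follows.

\begin{lem}\label{lem:step}
Fix a sequence of constants $(B_k)_{k\ge0}.$ For each $M\in\N$ there is $\mu(M)\ge8$ with the following property. Let $\mu\ge\mu(M)$ and $0\le\delta\le1,$ and let $v,E\in C_b^\infty$ satisfy
$$\|v\|_k\le B_k\mu^k,\qquad\|E\|_k\le B_k\delta^2\mu^{k-3}\quad(k\ge0),\qquad E=0\ \mbox{ for }t\notin I_\mu.$$
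Then there is $\tilde w\in\cD,$ with $\|\tilde w\|_0\le2\delta,$ such that $w=\Sigma_{\mu^{16}}\tilde w$ satisfies
$$\|Pw-2vw-w^2+E\|_M\le\mu^{-M}.$$
\end{lem}

The lemma is proved in Sections \ref{sec:classes} to \ref{sec:corr}.

\begin{proof}[Proof of Proposition {\rm\ref{prop:strip}}]
Take $B_k=\|v\|_k+4C_k$ and $C=C_{49}+1.$ Let $\mu_0=\max(\mu(49),4C),$ $\mu_{i+1}=\mu_i^{16}$ and $\e_0=\mu_0^{-3}.$ Choose integers $M_i\ge49,$ tending to infinity, such that $\mu_i\ge\mu(M_i).$

Start from $v_0=v$ and $R_0=R.$ Given $v_i$ and $R_i,$ put $\delta_i=(\mu_i^3\|R_i\|_0)^{1/2}$ and $E_i=\Sigma_{\mu_i}R_i.$ Let $w_i$ be given by Lemma \ref{lem:step} for $(M_i,\mu_i,\delta_i,v_i,E_i),$ and set
$$v_{i+1}=v_i+w_i,\qquad R_{i+1}=Pw_i-2v_iw_i-w_i^2+R_i\in\cD.$$
By \eqref{smoothing}, the hypotheses of the lemma hold at step $i$ as long as $\delta_l\le2^{-l}$ for all $l\le i.$ This is true for $i=0.$ If it is true for some $i,$ then $\|R_{i+1}-(R_i-E_i)\|_{M_i}\le\mu_i^{-M_i},$ so that for $k\le M_i,$
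\be\label{rec}
\|R_{i+1}\|_k\le C_k\|R_i\|_k+1,\qquad\|R_{i+1}\|_0\le\mu_i^{-k}\big(C_k\|R_i\|_k+1\big).
\ee
With $k=49,$ we get inductively $\|R_{i+1}\|_{49}\le C^{i+1},$ and
$$\delta_{i+1}^2=\mu_i^{48}\|R_{i+1}\|_0\le C^{i+1}/\mu_i\le4^{-i-1},$$
since $\mu_i\ge\mu_0^{i+1}.$ Thus the construction continues for all $i.$

For fixed $k,$ \eqref{rec} holds for all large $i,$ so $\|R_i\|_k$ grows at most geometrically. The second bound in \eqref{rec} then gives $\delta_{i+1}=O(\mu_i^{-\infty}).$ As $\|w_{i+1}\|_k\le2C_k\delta_{i+1}\mu_i^{256k},$ the sums $W_i=w_0+\dots+w_i$ converge in every $C^k$ norm to some $w\in\cD.$ Finally, $PW_i-2vW_i-W_i^2+R=R_{i+1}$ tends to $0$ uniformly.
\end{proof}

\subsection{Mean terms and pulses}\label{sec:classes}

We turn to Lemma \ref{lem:step}. We may assume $\delta>0.$ All objects below are families indexed by the admissible $(\mu,\delta,v,E),$ with $\mu$ large. Implicit constants are uniform in these parameters and in the integer $n.$ Let
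$$\omega=\mu^5,\qquad\ell=\mu^{-4},\qquad t_n=n\ell,\qquad\tau_n=\omega(t-t_n).$$
The pulses have duration $1/\omega$ and are centered at the times $t_n$ with $n\in\mathcal J:=\{n:\ t_n\in I_{2\mu}\}.$ Their phases are
$$\vartheta_n=\beta_n(\omega^3x_1+\omega^2x_2),\qquad\beta_n=(1+t_n)^{1/2}.$$
We say that a time is \emph{central} if it is at distance $O(\ell)$ from $I_\mu.$ Central times lie in $I_{2\mu}$ for large $\mu.$

The class $\cM$ of mean terms consists of the functions $f$ which vanish except at central times and satisfy $|\p_t^i\p_x^\alpha f|\lesssim\omega^i\mu^{|\alpha|}$ for all $i,\alpha.$ The class $\cO$ of oscillating terms consists of the sums
$$\sum_{n\in\mathcal J}\ \sum_{0<|k|\lesssim1}f_{n,k}(t,x)\,e^{ik\vartheta_n},\qquad k\in\mathbb Z,$$
whose amplitudes are supported in $\{|\tau_n|\le\mu/3\}$ and satisfy
$$|\p_t^i\p_x^\alpha f_{n,k}|\lesssim\omega^i\mu^{|\alpha|}(1+|\tau_n|)^{-q}\qquad\mbox{for all }i,\alpha,q,$$
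with $f_{n,k}=0$ for $k<0$ unless $t_n$ is central.

Since $\omega\ell=\mu,$ amplitudes with different $n$ have disjoint supports. In a product of oscillating terms, a harmonic $k\le0$ can only arise from a factor with $k<0.$ Hence
\be\label{algebra}
\cM\cM\subset\cM,\qquad\cM\cO\subset\cO,\qquad\cO\cO\subset\cM+\cO,\qquad v\cM\subset\cM,\qquad v\cO\subset\cO.
\ee
Every $f\in\cM+\cO$ belongs to $\cD$ and satisfies $\|f\|_k\lesssim\mu^{15k}.$ We use the truncated Gaussian $\gamma(\tau)=\phi(6\tau/\mu)e^{-\tau^2/2}.$

\begin{lem}\label{lem:osc}
{\rm(i)} Let $W=\sum_na_n(x)\gamma(\tau_n)e^{\pm i\vartheta_n}\in\cO,$ with $|\p_x^\alpha a_n|\lesssim\mu^{|\alpha|}.$ Then $PW\in\omega^{11}\mu^{-4}\cO.$

{\rm(ii)} For every $R\in\cO$ there is $W\in\cO$ such that $PW-\omega^{11}R\in\omega^{11}\mu^{-4}\cO.$
\end{lem}

\begin{proof}
Apply $P$ to a term $fe^{ik\vartheta_n}$ of an element of $\cO.$ When all spatial derivatives fall on the phase, the operators $\p_2^6,$ $\p_t\p_1^2\p_2^2$ and $(1+t)\p_1^4$ act on $f$ as
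$$-k^6\beta_n^6\omega^{12},\qquad k^4\beta_n^4\omega^{11}\p_\tau,\qquad k^4\beta_n^4\omega^{12}(\beta_n^2+\tau/\omega),$$
respectively, where $\tau=\tau_n$ and $\p_\tau=\omega^{-1}\p_t.$ Their other contributions have size at most $\omega^{10}\mu,$ $\omega^9\mu$ and $\omega^9\mu,$ and $\p_t^6$ has size $\omega^6.$ Since $\omega^{10}\mu=\omega^{11}\mu^{-4},$ we have, modulo $\omega^{11}\mu^{-4}\cO,$
\be\label{Pk}
P(fe^{ik\vartheta_n})\equiv k^4\beta_n^4\omega^{11}e^{ik\vartheta_n}\big(\p_\tau+\tau-(k^2-1)\beta_n^2\omega\big)f.
\ee
Now $(\p_\tau+\tau)\gamma$ is $O(\mu^{-\infty})$ in every Schwartz seminorm. This proves (i).

In (ii) we treat each amplitude $R_{n,k}$ of $R$ separately. For $|k|\ge2,$ we take $f=-R_{n,k}/(k^4(k^2-1)\beta_n^6\omega).$ The term $(\p_\tau+\tau)f$ in \eqref{Pk} then contributes an error in $\omega^{10}\cO.$ For $k=\pm1,$ we take $f=\beta_n^{-4}\phi(6\tau/\mu)\tilde f,$ where
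$$\tilde f(\tau,x)=\int_0^\tau e^{(\tau'^2-\tau^2)/2}R_{n,k}(\tau',x)\,d\tau'$$
solves $(\p_\tau+\tau)\tilde f=R_{n,k}.$ The kernel is at most $1,$ and at most $e^{-3\tau^2/8}$ for $|\tau'|\le|\tau|/2.$ Thus $\mu^{-|\alpha|}\p_x^\alpha\tilde f$ decays rapidly in $\tau,$ and by the equation so do its $\tau$-derivatives. The truncation costs $O(\mu^{-\infty}).$
\end{proof}

\subsection{Concentration of the mean terms}

\begin{lem}\label{lem:mean}
Every $R\in\cM$ can be written as
$$R=\p_t^6Y+\mu\sum_na_n(x)\gamma(\tau_n)^2,$$
where $Y\in\mu^{-23}\cM,$ $|\p_x^\alpha a_n|\lesssim\mu^{|\alpha|},$ and $a_n=0$ unless $t_n$ is central. Moreover $(P-\p_t^6)Y\in\mu^{-14}\cM.$
\end{lem}

\begin{proof}
By a partition of unity at scale $\ell,$ write $R=\sum R_n$ with $R_n\in\cM$ supported in $\{|t-t_n|\le\ell\}.$ Fix $n$ and use the variable $z=(t-t_n)/\ell,$ so that $\tau_{n+i}=\mu(z-i).$ As $\mu\to\infty,$
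$$\int z^q\,\mu\,\gamma(\mu(z-i))^2\,dz\longrightarrow\sqrt\pi\,i^q,\qquad i,q\in\{0,\dots,5\}.$$
The limit is an invertible Vandermonde matrix. So there are $a_{n,i}(x),$ with $|\p_x^\alpha a_{n,i}|\lesssim\mu^{|\alpha|},$ such that
$$D_n=R_n-\mu\sum_{i=0}^5a_{n,i}\,\gamma(\tau_{n+i})^2\in\mu\cM$$
has vanishing moments in $t$ up to order five, for each $x.$ Its sixth primitive $Y_n,$ taken from $t=-\infty,$ is then supported in $\{-1\le z\le6\}.$ We have $|\p_t^q\p_x^\alpha Y_n|\lesssim\mu^{1+|\alpha|}\ell^{6-q}$ for $q\le6,$ and $|\p_t^q\p_x^\alpha Y_n|\lesssim\mu^{1+|\alpha|}\omega^{q-6}$ for $q\ge6.$ As $\omega\ell\ge1,$ this gives $Y_n\in\mu\ell^6\cM=\mu^{-23}\cM.$ The supports have bounded overlap, so we may sum over $n.$ The last claim holds because $P-\p_t^6$ maps $\cM$ into $\mu^9\cM.$
\end{proof}

\subsection{Conclusion: proof of Lemma \ref{lem:step}}\label{sec:corr}

Let $\cR(w)=Pw-2vw-w^2+E,$ and introduce the train of pulses
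$$w_\star=\delta\sum_{n\in\mathcal J}\gamma(\tau_n)e^{i\vartheta_n}\in\delta\cO.$$
We claim that for each integer $p\ge2$ there is $w^{(p)}$ such that
\be\label{induction}
w^{(p)}-w_\star\in\delta\mu^{-2}(\cM+\cO),\qquad\cR(w^{(p)})\in\mu^{-p}\big(\delta^2\mu^{-1}\cM+\delta\omega^{11}\mu^{-2}\cO\big).
\ee
For $p=2,$ take $w^{(2)}=w_\star.$ Indeed $E\in\delta^2\mu^{-3}\cM,$ and $Pw_\star\in\delta\omega^{11}\mu^{-4}\cO$ by Lemma \ref{lem:osc}(i). The remaining term $2vw_\star+w_\star^2$ has only positive harmonics, so it belongs to $\delta\cO.$

Assume \eqref{induction} for some $p.$ With $\e=\mu^{-p},$ write
$$\cR(w^{(p)})=\e\big(\delta^2\mu^{-1}R^0+\delta\omega^{11}\mu^{-2}R^1\big),\qquad R^0\in\cM,\quad R^1\in\cO.$$
Let $Y$ and $a_n$ be given by Lemma \ref{lem:mean} for $R^0,$ and $W$ by Lemma \ref{lem:osc}(ii) for $R^1.$ We set $w^{(p+1)}=w^{(p)}+w',$ where
$$w'=\e\big(\delta H-\delta\mu^{-2}W-\delta^2\mu^{-1}Y\big),\qquad H=\frac12\sum_na_n\gamma(\tau_n)e^{-i\vartheta_n}\in\cO.$$
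Since $\e\le\mu^{-2},$ the first condition in \eqref{induction} is preserved. We have $2w_\star H=\delta\sum a_n\gamma(\tau_n)^2,$ hence the exact cancellation
$$\delta^2\mu^{-1}(R^0-\p_t^6Y)-2\delta w_\star H=0.$$
What remains is
$$\begin{aligned}
\cR(w^{(p+1)})={}&\e\delta\Big(PH+\mu^{-2}(\omega^{11}R^1-PW)-2v(H-\mu^{-2}W)\Big)\\
&-\e\delta^2\mu^{-1}(P-\p_t^6-2v)Y\\
&-2w_\star(w'-\e\delta H)-2(w^{(p)}-w_\star)w'-(w')^2.
\end{aligned}$$
The first line belongs to $\e\delta\omega^{11}\mu^{-4}\cO,$ by Lemma \ref{lem:osc}. The second belongs to $\e\delta^2\mu^{-15}\cM,$ by Lemma \ref{lem:mean}. The third belongs to $\e\delta^2\mu^{-2}(\cM+\cO),$ by \eqref{algebra}, because $w'\in\e\delta(\cM+\cO)$ and $w'-\e\delta H\in\e\delta\mu^{-2}(\cM+\cO).$ This proves \eqref{induction} for $p+1.$

Given $M,$ take $\tilde w=w^{(p)}$ with $p=16M+54.$ Then
$$\|\tilde w\|_0\le\delta\big(1+O(\mu^{-2})\big),\qquad\|\cR(\tilde w)\|_M\lesssim\mu^{53+15M-p}=\mu^{-M-1}.$$
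By \eqref{smoothing}, $\|\tilde w-\Sigma_{\mu^{16}}\tilde w\|_{M+6}\lesssim\mu^{16(M+6)-k}$ for every $k\ge M+6.$ So the smoothing changes $\cR$ by $O(\mu^{-\infty})$ in $C^M.$ Lemma \ref{lem:step} follows for $\mu$ large enough, and the proof of Theorem \ref{th:3} is complete.

\appendix

\section{Dyadic estimates}\label{app:A}

\subsection{Paralinearization}

The following is a blockwise form of the Bony--Meyer theorem \cite{Bo,Mey}. The multipliers act on $\R^d.$

\begin{lem}\label{lem:para}
Let $0<\theta<1,$ $r>0,$ $M\in\N,$ $G\in C_c^\infty(\R^d\times\R^p)$ and $V\in H^r\cap C^{0,\theta}(\R^d;\R^p).$ Then
$$\|\Delta_jG(\cdot,V)-\p_VG(\cdot,V)\Delta_jV\|_{L^2}\lesssim2^{-jM}+2^{-j\theta}\sum_{k\ge0}\min(1,2^{(k-j)M})\|\Delta_kV\|_{L^2}.$$
The constant is uniform for $G$ in a bounded subset of $C_c^\infty$ and $V$ in a bounded subset of $C^{0,\theta}.$
\end{lem}

\begin{proof}
We have $G(x,V)=G(x,0)+\sum_{k\ge0}m_k\Delta_kV,$ with
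$$m_k=\int_0^1\p_VG(x,S_{k-1}V+\tau\Delta_kV)\,d\tau.$$
The $m_k$ are bounded in $C^{0,\theta},$ and
$$\|m_k-\p_VG(\cdot,V)\|_{L^\infty}\lesssim2^{-k\theta},\qquad\|\p^\alpha m_k\|_{L^\infty}\lesssim2^{k(|\alpha|-\theta)}\quad(\alpha\ne0).$$
The term $G(x,0)$ contributes $O(2^{-jM}).$ For $k\ge j-4,$ the contribution of index $k$ is
$$[\Delta_j,m_k]\Delta_kV+(m_k-\p_VG(\cdot,V))\Delta_j\Delta_kV.$$
By Schur's test on the kernel of the commutator, its norm is $\lesssim2^{-j\theta}\|\Delta_kV\|_{L^2}.$ For $k<j-4,$ by spectral localization the contribution is $\Delta_j\big(((1-S_{j-4})m_k)\Delta_kV\big),$ and
$$\|(1-S_{j-4})m_k\|_{L^\infty}\lesssim2^{-j(M+1)}2^{k(M+1-\theta)}\le2^{-j\theta}2^{(k-j)M}.$$
Summing over $k$ gives the result.
\end{proof}

\subsection{The space $\cB$}

We use the notation \eqref{def:B}--\eqref{def:O}, with $a>d/2.$

\begin{lem}\label{lem:B}
{\rm(i)} If $f=O_\la(\e),$ then $\|\p^\alpha f\|_{L^\infty}\lesssim\e\la^{|\alpha|+d/2},$ $\sup_t\|f(t)\|_{H^s}\lesssim\e\la^s,$ and $\|f\|_\cB\lesssim\e\la^a.$

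{\rm(ii)} If $f_j=O_{2^j}(\e2^{-ja})$ uniformly in $j,$ then $\|\sum_jf_j\|_\cB\lesssim\e.$

{\rm(iii)} If $f,g\in\cB,$ then $\Delta_jf=O_{2^j}(2^{-ja}\|f\|_\cB),$ $\|\p^\alpha S_jf\|_{L^\infty}\lesssim2^{j|\alpha|}\|f\|_\cB,$ and $\|fg\|_\cB\lesssim\|f\|_\cB\|g\|_\cB.$
\end{lem}

\begin{proof}
The first two bounds in (i) follow from the Gagliardo--Nirenberg inequality and from interpolation. The multipliers are convolutions with integrable kernels, so Bernstein's inequalities hold for $\|\cdot\|.$ Thus $f=O_\la(\e)$ implies $\|\Delta_if\|\lesssim\e\min(1,(2^{-i}\la)^K)$ for an integer $K>a.$ This gives the last bound in (i), and (ii) after summation. The first statement in (iii) is Bernstein's inequality, and the second follows from it by (i), since $a>d/2.$ For the third, apply (ii) to $fg=\sum_j(S_jf\,\Delta_jg+\Delta_jf\,S_{j-1}g).$
\end{proof}

\section{A growth bound for systems with constant coefficients}\label{app:B}

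The next lemma needs no hypothesis on the spectrum. A solution which stays moderate on a longer time interval can grow no faster than a Jordan block of size $N$ allows.

\begin{lem}\label{lem:growth}
Let $A=(A_1,\dots,A_d)$ be constant $N\times N$ matrices. Let $\mu,\tau>0,$ $L\ge2$ and $\tau'=L^N\tau.$ Suppose that $z\in C^0([0,\tau'],L^2(\R^d))$ has spectrum in $\{|\xi|\le3\mu\}$ and solves $\p_tz+A\cdot\p_xz=f,$ with $f\in L^1([0,\tau'],L^2).$ Then
$$\sup_{[0,\tau]}\|z\|_{L^2}\lesssim(1+\mu\tau')^{N-1}\Big(\|z(0)\|_{L^2}+\int_0^{\tau'}\big(\|f\|_{L^2}+\mu e^{-L}\|z\|_{L^2}\big)\,dt\Big).$$
The constant depends only on $N,$ $d$ and a bound for $|A|.$
\end{lem}

\begin{proof}
Consider first a scalar equation $\zeta'+c\zeta=h$ on $[0,L\tau].$ If ${\rm Re}\,c\ge-1/\tau,$ we integrate forward from $0.$ Otherwise we integrate backward:
$$\zeta(t)=e^{c(L\tau-t)}\zeta(L\tau)-\int_t^{L\tau}e^{c(t'-t)}h(t')\,dt'.$$
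In both cases,
\be\label{scalar}
\sup_{[0,\tau]}|\zeta|\le e\Big(|\zeta(0)|+\int_0^{L\tau}|h|\,dt+e^{-L}|\zeta(L\tau)|\Big).
\ee
Now fix $\xi,$ and let $Z=\hat z(\cdot,\xi),$ so that $Z'+MZ=\hat f$ with $M=i\xi\cdot A$ and $|M|\lesssim\mu.$ After a unitary change of basis, $M$ is upper triangular. Let
$$D=|Z(0)|+\int_0^{\tau'}|\hat f|\,dt+e^{-L}\sup_{[0,\tau']}|Z|,\qquad s_k=\max_{l\ge k}\ \sup_{[0,L^{k-1}\tau]}|Z_l|,$$
with $s_{N+1}=0.$ We apply \eqref{scalar} to the $k$th equation, with $L^{k-1}\tau$ in place of $\tau.$ This gives $s_k\lesssim D+(1+\mu\tau')s_{k+1},$ hence $s_1\lesssim(1+\mu\tau')^{N-1}D.$ The equation also gives
$$\sup_{[0,\tau']}|Z|\lesssim|Z(0)|+\int_0^{\tau'}\big(\mu|Z|+|\hat f|\big)\,dt.$$
We insert this in $D,$ take the $L^2$ norm in $\xi,$ and use Minkowski's inequality and Plancherel's theorem.
\end{proof}

\end{document}
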